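# The anytime capacity of binary-input symmetric channels and an exact data-rate theorem for control over noisy channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to boundary cases, which linear plants can be stabilized in mean square over a binary-input symmetric channel with feedback. The plant may have any dimension, and the disturbances may be unbounded. A scalar plant with gain $a$, controlled over a binary symmetric channel with crossover probability $p$, has threshold $|a|=2\,(p^{1/3}+(1-p)^{1/3})^{-3/2}$. The same code determines the feedback anytime capacity of these channels, and that of every discrete memoryless channel in an explicit high-rate range. It also determines the fixed-length reliability function with feedback of binary-input symmetric channels at all rates.

## 1. Setting and results

### 1.1 Definitions

Logarithms are natural. A discrete memoryless channel (DMC) has finite alphabets and transition probabilities $W_x(y)$. We assume that its Shannon capacity $C_{\rm Sh}$ is positive. It is *binary-input symmetric* (BMS) if its inputs are $0,1$ and $W_1(y)=W_0(\bar y)$ for an involution $y\mapsto\bar y$. The binary symmetric channel (BSC) is the basic example. The encoder always sees past outputs.

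For an input law $P$, put
$$G_\sigma(P,y)=\Big(\sum_xP(x)W_x(y)^{1/(1+\sigma)}\Big)^{1+\sigma},\qquad E_0(\rho)=\max_P\Big[-\log\sum_yG_\rho(P,y)\Big].$$
We use the following standard facts [13].

- $G_\sigma$ is nonincreasing and log-convex in $\sigma\ge0$.
- $E_0$ is continuous and strictly increasing.
- For a BMS channel the uniform $P$ is optimal, and $E_0$ is smooth and concave with $E_0'(0)=C_{\rm Sh}$. We then write $G_\sigma(y)$ for the uniform $P$.

For a BMS channel, also put
$$F=-\log\sum_yW_0(y)^{2/3}W_1(y)^{1/3}\ \le\ \lim_{\rho\to\infty}E_0(\rho).$$

**Control.** The plant is $S_{t+1}=AS_t+BU_t+Z_t$ in $\mathbb R^k$, with $(A,B)$ stabilizable. The channel input $X_t$ is a function of $(S_0^t,Y_0^{t-1})$, and $U_t$ is a function of $Y_0^t$. Fix $\eta>0$. We assume that $S_0,Z_0,Z_1,\dots$ are independent, with uniformly bounded moments of some order $q>3\eta$. Gaussian noise qualifies. The plant is *$\eta$-stabilizable* if some encoder and controller achieve $\sup_t\mathbb E|S_t|^\eta<\infty$.

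Let $h_1\ge\dots\ge h_k$ be the values $\max(0,\log|z|)$ over the eigenvalues $z$ of $A$. Put $H(j)=h_1+\dots+h_j$, and interpolate $H$ linearly on $[1,k]$.

**Anytime capacity** [3]. Independent fair bits arrive at the encoder, the $i$th at time $t_i=\lceil i\log 2/R\rceil$. A code has reliability $\alpha$ if, for some $K$ and all $t,d$,
$$\mathbb P(\text{some bit with }t_i\le t-d\text{ is decoded wrongly at time }t)\le Ke^{-\alpha d}.$$
The supremum of the rates $R$ admitting such a code is $C_{\rm any}(\alpha)$.

### 1.2 Previous results

Han, Kostina, Hassibi and Sabag [1] study linear codes for Gaussian channels, and observe that tight conditions for stabilization over noisy channels are rare. Jin, Li, Hara and Chen [2] have since solved that linear problem. We address the question for unrestricted codes and discrete noisy channels.

Sahai and Mitter [3] proved that a scalar plant with bounded noise has threshold $\log|a|=C_{\rm any}(\eta\log|a|)$. For the average-power Gaussian channel, $C_{\rm any}$ equals the Shannon capacity. For symmetric DMCs, Sahai [4] proved the *uncertainty-focusing bound*
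$$C_{\rm any}(\alpha)\le\alpha/E_0^{-1}(\alpha).$$
He attained it for erasure channels and for symmetric channels with positive zero-error capacity. For the BSC, random tree codes and the schemes of [4, 5, 6] leave a gap. To my knowledge, neither its anytime capacity nor its mean-square threshold was known, even for scalar plants.

For vector plants, Nair and Evans [7] settled noiseless links. Minero et al. [8] gave separate necessary and sufficient conditions for noiseless links of random rate, which include erasure channels.

For fixed-length codes on the BSC with feedback, Berlekamp [9] found the zero-rate error exponent $F$. The sphere-packing and straight-line upper bounds apply [9, 10]. The lower bounds of Zigangirov [11] and Burnashev [12] meet them at zero rate and above a critical rate, but not in between.

### 1.3 New results

Put $F_0=\frac23E_0(\frac12)>0$.

**Theorem 1 (data-rate theorem).** Consider the condition
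$$\frac\eta s\,H(s)<E_0\Big(\frac\eta s\Big)\qquad\text{for all }s\in[1,k].\tag{1}$$
It implies $\eta$-stabilizability in each of these cases:

- **(a)** the channel is BMS, $h_1=\dots=h_k$, and $\eta h_1<F$;
- **(b)** the channel is BMS and $\eta\le2$;
- **(c)** the channel is any DMC and $\eta h_1<F_0$.

Conversely, suppose $S_0$ has a density and the plant is $\eta$-stabilizable. Then (1) holds with $\le$, for every DMC. For a BMS channel, also $\eta h_1\le F$.

Thus a scalar plant over a BMS channel has threshold
$$\eta\log|a|=\min\{E_0(\eta),F\}$$
for every moment $\eta$.

For BMS channels, only integer $s$ need be checked in (1). Indeed, $E_0$ is concave, and $\rho H(\eta/\rho)$ is affine between consecutive points $\rho=\eta/j$. In particular, the mean-square condition over the BSC is
$$e^{h_1+\dots+h_j}<2\Big(p^{\frac j{j+2}}+(1-p)^{\frac j{j+2}}\Big)^{-\frac{j+2}2},\qquad j=1,\dots,k.$$
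For $p=0.1$ the scalar threshold is $1.170$. Random tree codes give $1.077$, and the Shannon bound is $1.445$.

**Theorem 2 (anytime capacity).** For every BMS channel,
$$C_{\rm any}(\alpha)=\begin{cases}\alpha/E_0^{-1}(\alpha),&0<\alpha<F,\\0,&\alpha>F.\end{cases}$$
For every DMC, the first formula holds when $0<\alpha<F_0$.

**Theorem 3 (fixed-length codes).** For every BMS channel and $0<R<C_{\rm Sh}$, the optimal error exponent of fixed-length feedback codes of rate $R$ is
$$\sup_{\rho\ge0}\big[\min\{E_0(\rho),F\}-\rho R\big].$$

The main new content is achievability. The converses adapt arguments of Berlekamp and Arıkan [9, 14], and are included for completeness. We do not decide the cases of equality, and we make no claim of computational efficiency.

**Method.** The receiver keeps many hypotheses about the state. Its error can be large because one hypothesis is too coarse, or because two distant hypotheses are confused. Our potential has a term for each such danger. At each step the encoder either separates the hypotheses, or refines the leading one while all others send a fixed symbol. An adjustable Rényi order, which we call the *tilt*, lets one channel use act on both kinds of term. This avoids the loss from time-sharing between data and confirmation.

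Splitting messages according to a potential goes back to [9, 11, 15]. The smoothing is in the spirit of Blackwell approachability [16], and the boxes of Section 4 follow adaptive quantizers such as [7].

## 2. One-step inequalities

For $\rho>0$ and $0\le u\le\frac13$, set
$$\lambda_u=1-\tfrac32u,\qquad \sigma_u=\frac{\rho\lambda_u}{1-u}.$$
With $0^0=1$, define the exponents of the encoder's two moves by
$$e^{-\mathcal E(\rho,u)}=\inf_{P,x}\sum_yW_x(y)^uG_{\sigma_u}(P,y)^{1-u},\qquad e^{-\mathcal F}=\sup_{\frac13\le a\le\frac23}\ \min_{x,x'}\sum_yW_x(y)^aW_{x'}(y)^{1-a}.$$

**Lemma 4.**

- (a) For a BMS channel, $\mathcal F=F$ and $\mathcal E(\rho,u)\ge\min\{E_0(\rho),F\}$.
- (b) For a BMS channel, $F\ge E_0(2)$ and $\mathcal E(\rho,u)\ge\lambda_uE_0(\rho)+(1-\lambda_u)E_0(2)$.
- (c) For every DMC, $\mathcal F\ge F_0$ and $\mathcal E(\rho,u)\ge\lambda_uE_0(\rho)+(1-\lambda_u)F_0$.

*Proof.* Since $\mathcal E(\rho,0)=E_0(\rho)$, assume $u>0$. Write
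$$\lambda=\lambda_u,\qquad N=1+\rho,\qquad\kappa=(1-u)(1+\sigma_u)=\lambda N+u/2.$$
In pointwise inequalities we may assume by continuity that all likelihoods are positive.

**(a)** The sum $\sum_yW_0^aW_1^{1-a}$ is convex in $a$ and symmetric about $\frac12$. Hence $\mathcal F=F$.

Put $\gamma=u/2$, $v=1-\frac43u$ and $w=v+\gamma$. Give input $0$ probability $P=1/(v+w)=1/(2-\frac{13}6u)$. We show that for each $y$,
$$W_1^u\,G_{\sigma_u}(P,y)^{1-u}\le(1-\gamma P)\,G_\rho(y)+\gamma P\,W_0^{2/3}W_1^{1/3}.\tag{2}$$
Summing over $y$ then proves (a).

Let $\operatorname{kl}$ denote binary relative entropy. For $p\in[0,1]$, put $a=vp/(1-\gamma p)$ and
$$\Delta(p)=\lambda\operatorname{kl}(p,P)-(1-\gamma p)\operatorname{kl}(a,\tfrac12).$$
We claim $\Delta\ge0$. Since $a=\frac12$ at $p=P$, we have $\Delta(P)=\Delta'(P)=0$. Also
$$\Delta''(p)=\frac{\lambda}{p(1-p)}-\frac v{p(1-wp)(1-\gamma p)}.$$
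This has the sign of the quadratic $\lambda(1-wp)(1-\gamma p)-v(1-p)$, which is negative at $0$ and positive at $1$. So $\Delta$ is strictly concave on some $[0,p_0]$ and convex on $[p_0,1]$.

Put $z=\frac{13}{12}u$. The inequality $\log t\ge2(t-1)/(t+1)$ for $t\ge1$ gives
$$\log\frac1{1-P}=\log2+\log\frac{1-z}{1-2z}\ge\log2+\frac z{1-\frac32z}\ge\log 2+\frac z\lambda.$$
Hence $\Delta(0)\ge u(\frac{13}{12}-\frac32\log2)>0$. This forces $P>p_0$, since otherwise concavity would give $\Delta(0)<0$. Therefore $\Delta\ge0$ on $[p_0,1]$ by convexity, and then on $[0,p_0]$ by concavity.

Joint convexity gives $\operatorname{kl}(\gamma p,\gamma P)\le\gamma\operatorname{kl}(p,P)$. Since $\kappa=\lambda N+\gamma$, we obtain
$$\kappa\operatorname{kl}(p,P)\ge N(1-\gamma p)\operatorname{kl}(a,\tfrac12)+\operatorname{kl}(\gamma p,\gamma P).$$

By homogeneity, take $W_1=1$ and $W_0=e^L$ in (2). We use the identity
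$$\log\big(Pe^x+(1-P)e^{x'}\big)=\max_p\,[px+(1-p)x'-\operatorname{kl}(p,P)].$$
The logarithm of the left side of (2) is $\max_p[(1-u)pL-\kappa\operatorname{kl}(p,P)]$. Because $(1-u)p=(1-\gamma p)a+\frac23\gamma p$, the bracket is at most
$$(1-\gamma p)\big[aL-N\operatorname{kl}(a,\tfrac12)\big]+\gamma p\cdot\tfrac23L-\operatorname{kl}(\gamma p,\gamma P).$$
Two more uses of the identity bound this by the logarithm of the right side of (2).

**(b)** Expanding the cube gives $e^{-E_0(2)}=\frac14+\frac34e^{-F}\ge e^{-F}$.

Let $\psi=\log\cosh$. We first show that
$$\psi(L)+6\psi\big((L-\tanh L)/3\big)\le9\psi(L/3).\tag{3}$$
Put $T=\tanh L$, $t=\tanh(L/3)$ and $z=3t^2$. The triple-angle formulas give
$$\psi(L)=3\psi(L/3)+\log(1+z),\qquad 3t-T=\frac{8t^3}{1+z}.$$
Since $\psi''\le1$,
$$6\psi\big((L-T)/3\big)\le6\psi(L/3)-2tT+\frac{T^2}3=6\psi(L/3)-z+\frac{64z^3}{81(1+z)^2}.$$
It remains to check that $\frac{64z^3}{81(1+z)^2}\le z-\log(1+z)$. Both sides vanish at $0$, and their derivatives are ordered because $z(3+z)\le\frac98(1+z)^2$. This proves (3).

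Now take $x=1$, and give input $0$ probability $(1+m)/2$, where $m=u/(1-u)$. Write $W_0=\mu e^L$, $W_1=\mu e^{-L}$ and $c=(1-u)/\kappa\le1$. The summand in $\mathcal E$ is
$$\mu e^{-uL}\cosh^\kappa(cL)\,(1+m\tanh cL)^\kappa\le\mu\exp\big[\kappa\psi(cL)-u(L-c^{-1}\tanh cL)\big].$$
Average this over $y$ and $\bar y$, that is, over $\pm L$. Since $|L-c^{-1}\tanh cL|\le|L-\tanh L|$, the average is at most
$$\mu\exp\big[\kappa\psi(cL)+\psi\big(u(L-\tanh L)\big)\big].$$
Convexity of $\psi$ gives
$$\kappa\psi(cL)\le\lambda N\psi(L/N)+\tfrac u2\psi(L),\qquad\psi\big(u(L-\tanh L)\big)\le3u\,\psi\big((L-\tanh L)/3\big).$$
By (3), the average is therefore at most $G_\rho(y)^\lambda G_2(y)^{1-\lambda}$. Sum over $y$ and apply Hölder's inequality.

**(c)** Let $P^*$ attain $E_0(\frac12)$. For any output law $Q$, Hölder's inequality gives
$$\sum_xP^*(x)\sum_yW_x^{2/3}Q^{1/3}\le e^{-F_0}.\tag{4}$$
The mean of $\sum_yW_x^aW_{x'}^{1-a}$ over independent $x,x'\sim P^*$ is convex in $a$ and symmetric about $\frac12$. So (4), with $Q=W_{x'}$, gives $\mathcal F\ge F_0$.

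Next let $P$ attain $E_0(\rho)$, and let $Q=G_0(P,\cdot)$ be its output law. Log-convexity gives $G_{\sigma_u}^{1-u}\le G_\rho^\lambda Q^{u/2}$. Thus
$$W_x^uG_{\sigma_u}^{1-u}\le G_\rho^\lambda\,\big(W_x^{2/3}Q^{1/3}\big)^{1-\lambda}.$$
Choose $x$ by (4) and apply Hölder's inequality. ∎

Let $\mathcal K$ be a compact set of pairs $(\rho,\alpha)$ with $\rho>0$ and $0\le\alpha\le\beta$. Call $(\mathcal K,\beta)$ *admissible* if
$$\beta<\mathcal F\quad\text{and}\quad\lambda_u\alpha+(1-\lambda_u)\beta<\mathcal E(\rho,u)\quad\text{for all }(\rho,\alpha)\in\mathcal K,\ u\in[0,\tfrac13].\tag{5}$$
Write $\rho_{\min}$ and $\rho_{\max}$ for the extreme values of $\rho$ on $\mathcal K$.

## 3. The code

For a fixed output history, let $\pi(E)$ be the joint probability of that history and a source event $E$. A further output $y$ multiplies $\pi$ by the density $W_X(y)$, where $X$ is the symbol sent. Write $\pi_y$ for the measure after a further string $y$. Then $\sum_y\pi_y=\pi$, where the sum is over strings of a fixed length.

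A *configuration* consists of:

- such a measure $\pi$;
- a countable partition of the source space into *hypotheses* $\omega$;
- a symmetric real kernel $r$ with $r_{\omega\omega'}\ge r_{\omega\omega}$ for all $\omega,\omega'$.

Null hypotheses are always discarded.

Given $\delta\in(0,1)$, $\tau\ge1$ and real *scores* $\ell_\omega$, define
$$\Phi(\ell,r)=\delta\sum_\omega e^{(\ell_\omega+r_{\omega\omega})/\tau}+\sum_{\{\omega,\omega'\}}e^{([\ell_\omega,\ell_{\omega'}]+r_{\omega\omega'})/\tau}.$$
The second sum is over unordered pairs of distinct hypotheses, and
$$[\ell,\ell']=\tfrac13\max(\ell,\ell')+\tfrac23\min(\ell,\ell')=\min\big(\tfrac13\ell+\tfrac23\ell',\ \tfrac23\ell+\tfrac13\ell'\big).$$
The *potential* of the configuration is $\Psi=\Phi(\log\pi,r)^\tau$. A *leader*, denoted $*$, is a hypothesis of maximal score. Two properties are immediate.

**(P1)** $\Phi$ is nondecreasing in every argument. Adding $c$ to all scores, or to all kernel entries, multiplies $\Phi^\tau$ by $e^c$. Lowering one score by $c\geq0$ multiplies each term containing it by at most $e^{-c/(3\tau)}$.

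**(P2)** For $\omega\ne*$, the term of the pair $\{*,\omega\}$ is at least $e^{(\ell_\omega+r_{*\omega})/\tau}$. So the diagonal term of $\omega$ is at most $\delta$ times that pair term. Since $\tau\ge1$, it also follows, for the scores $\log\pi$, that
$$\sum_\omega\pi(\omega)e^{r_{\omega\omega}}\le\sum_\omega\pi(\omega)e^{r_{*\omega}}\le\delta^{-\tau}\Psi.\tag{6}$$

**Proposition 5.** Let $(\mathcal K,\beta)$ be admissible. There are $\epsilon,\delta\in(0,1)$ and $\tau\ge1$ such that, for every sufficiently large $b$ with $e^b$ an integer, there is a constant $C$ for which the following holds.

Let $n\ge1$ and $D=\lceil n(\beta+1)/(\rho_{\min}b)\rceil$. Take a configuration with $\Psi<\infty$. Give each hypothesis $\omega$ a pair $(\rho_\omega,\alpha_\omega)\in\mathcal K$ and a sequence of *digits*, which are random variables on $\omega$ with $e^b$ possible values. Declare any set of hypotheses *idle*.

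Then there is an $n$-step feedback encoder, using only the true hypothesis and its digits, with these properties.

1. For each output string $y$, each $\omega$ is cut into finitely many pieces determined by its digits. Each piece $\nu$ has a *label* of length $d_\nu\le D$, which is a prefix of the digit sequence throughout $\nu$. Idle hypotheses are not cut and have the empty label.

2. For pieces $\nu\subset\omega$ and $\nu'\subset\omega'$, put
$$r'_{\nu\nu'}=\begin{cases}r_{\omega\omega'}+n\beta,&\omega\ne\omega',\\ r_{\omega\omega}+n\alpha_\omega-\rho_\omega b\,d(\nu,\nu'),&\omega=\omega',\end{cases}$$
where $d(\nu,\nu')$ is the length of the longest common prefix of their labels. Then
$$\sum_y\Phi(\log\pi_y,r')^\tau\le Ce^{-\epsilon n}\Psi+Ce^{\beta n}\sum_{\omega\text{ idle}}\pi(\omega)e^{r_{\omega\omega}}.\tag{7}$$

*Proof.* **Step 1: constants.** Put $\tilde W=W+\zeta$, and define $\tilde G$ from $\tilde W$. With $\tilde W$ in place of $W$, the sums defining $\mathcal E$ and $\mathcal F$ are continuous in all parameters. They decrease to the original sums as $\zeta\downarrow0$.

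The parameters $(\rho,\alpha,u,a)$ at which the strict inequalities behind (5) hold for $\tilde W$ therefore form open sets that increase to the whole compact parameter set. Fix $\zeta\in(0,1]$ for which they hold everywhere. By uniform continuity and monotonicity in $\sigma$, there are $\epsilon,\delta\in(0,\frac13)$ such that:

**(A)** For every $a\in[\frac13,\frac23+\delta]$, some $x,x'$ satisfy $\sum_y\tilde W_x^a\tilde W_{x'}^{1-a}\le e^{-\beta-3\epsilon}$.

**(B)** For every $(\rho,\alpha)\in\mathcal K$ and $u\in[0,\frac13]$, some $P,x$ satisfy
$$\sum_y\tilde W_x(y)^u\,\tilde G_\sigma(P',y)^{1-u}\le e^{-\lambda_u\alpha-(1-\lambda_u)\beta-3\epsilon}$$
whenever $\|P'-P\|_\infty\le\delta$ and $\sigma\ge\max(0,\sigma_u-\delta)$.

Choose $\tau\geq1$, then $\Gamma$, then $b$, so that
$$\frac{(\beta+\log(2/\zeta))^2}{8\tau}\le\epsilon,\qquad e^{-\delta/(3\tau)}+(1+\delta^{-1})e^{-\Gamma/(3\tau)}\le1,\qquad b\ge\frac{\Gamma(\beta+1)}{\epsilon\rho_{\min}}.\tag{8}$$
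In particular, $\Gamma D\le\epsilon n+\Gamma$.

**Step 2: the state of the code.** Both terminals maintain pieces, labels and a working kernel $\tilde r$. A piece $\nu\subset\omega$ inherits $(\rho,\alpha)=(\rho_\omega,\alpha_\omega)$. It has a label length $d$ and a *tilt* $\sigma\in[0,\rho]$.

Digit number $d+1$ divides $\nu$ into cells $\nu_a$. Using the current measure $\pi$, put
$$\|\nu\|_\sigma=\Big(\sum_a\pi(\nu_a)^{1/(1+\sigma)}\Big)^{1+\sigma},\qquad f_a=\frac{\pi(\nu_a)^{1/(1+\sigma)}}{\sum_{a'}\pi(\nu_{a'})^{1/(1+\sigma)}}.$$
The derivative of $\log\|\nu\|_\sigma$ in $\sigma$ is the entropy of $f$, which lies in $[0,b]$. Thus
$$\pi(\nu)\le\|\nu\|_\sigma\le e^{b\sigma}\pi(\nu).$$

After $t$ steps, the score and diagonal entry of $\nu$ are defined by
$$\ell_\nu=\log\|\nu\|_\sigma+\frac{b\sigma^2}{2\delta}-\Gamma d,\qquad\tilde r_{\nu\nu}=r_{\omega\omega}+\alpha t-\rho b\Big(d+\frac\sigma\delta\Big).\tag{9}$$
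Each off-diagonal entry of $\tilde r$ increases by $\beta$ per step. Initially the pieces are the hypotheses, $d=\sigma=0$, and $\tilde r=r$.

A piece is *frozen* if it is idle or has $d=D$. Let $\Phi^\circ$ be $\Phi$ with the diagonal terms of frozen pieces omitted. Unless stated otherwise, it is evaluated at $(\ell,\tilde r)$. Initially $(\Phi^\circ)^\tau\le\Psi$.

**Step 3: preparation.** Before each transmission, run the following loop.

1. Pick a leader $\nu$. If it is frozen, stop.
2. Raise its tilt to a minimizer of $\Phi^\circ$ over $[\sigma,\rho]$. Its score does not decrease, so it remains a leader.
3. If all its $f_a$ are at most $\delta$, stop. Otherwise split off a cell with $f_a>\delta$ as a new piece $\nu'$, and return to 1.

In a split, the remainder of $\nu$ keeps its label and tilt. The new piece has the label extended by $a$, and tilt $\sigma'=\max(0,\sigma-\delta)$. Both inherit the kernel entries of $\nu$ with all other pieces. Their mutual entry is set to the current value of $\tilde r_{\nu\nu}$.

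Raising a tilt lowers a diagonal entry. In a split, $d+1+\sigma'/\delta\ge d+\sigma/\delta$, so the new diagonal entry is at most the old one. Since also $\alpha\le\beta$, every off-diagonal entry always dominates the two corresponding diagonal entries. Hence (P2) applies throughout.

*A split does not increase $\Phi^\circ$.* The norm of the remainder is $(1-f_a)^{1+\sigma}\|\nu\|_\sigma$, so its score drops by at least $\delta$. For the new piece,
$$\|\nu'\|_{\sigma'}\le e^{b\sigma'}\|\nu\|_\sigma,\qquad\sigma'+\frac{\sigma'^2}{2\delta}\le\frac{\sigma^2}{2\delta}.$$
Its score is therefore at least $\Gamma$ below the old score of $\nu$.

Let $\Sigma$ be the sum of the old terms containing $\nu$. By (P1), the corresponding terms of the remainder total at most $e^{-\delta/(3\tau)}\Sigma$. Those of $\nu'$ total at most $e^{-\Gamma/(3\tau)}\Sigma$. Comparison with the old diagonal term bounds their mutual term by $\delta^{-1}e^{-\Gamma/(3\tau)}\Sigma$. Now apply (8).

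*The loop stops.* Each split creates a new label, so each hypothesis admits a bounded number of splits. During the loop $\pi$ is fixed, and scores differ from log-masses by a bounded amount. The leader's mass is therefore bounded below, so only finitely many hypotheses are visited.

**Step 4: transmission.** If $\Phi^\circ=0$, send anything. Otherwise, normalize the terms of $\Phi^\circ$ to weights $w_e$ summing to one.

The exponent of term $e$ contains a convex combination $\langle c_e,\ell\rangle$ of scores. For pairs containing the leader $*$, take the leader's coefficient to be $\frac13$. If we keep the $c_e$ fixed while the scores change, we obtain an upper bound on the new $\Phi^\circ$, because $[\cdot,\cdot]$ is a minimum.

Let $\theta=\sum_ew_ec_e$, a probability vector on the pieces, and put $u=1-\theta_*$. Let $\lambda$ be the weight of the leader's diagonal term, with $\lambda=0$ if the leader is frozen. By the definition and (P2),
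$$u=\tfrac23(1-\lambda)+(\text{a nonnegative amount}),\qquad\theta_\nu\le\tfrac23+\delta\quad(\nu\ne*).\tag{10}$$

Write $\rho,\alpha,\sigma$ for the leader's parameters. If the leader is not frozen, then
$$(1-u)(\sigma+\delta)\ge\lambda\rho.\tag{11}$$
For $\sigma=\rho$, this follows from $\lambda\le1-u$. For $\sigma<\rho$, minimality and (9) give
$$0\le\tau\,\partial_\sigma^+\log\Phi^\circ\le(1-u)\Big(b+\frac{b\sigma}\delta\Big)-\frac{\lambda\rho b}\delta,$$
which is (11).

Suppose output $y$ raises each score by at most $\Delta_\nu(y)\in[\log\zeta,\log2]$. Hoeffding's lemma for the weights $w_e$, together with (8), gives
$$\Big(\frac{\Phi^\circ_{\rm new}(y)}{\Phi^\circ}\Big)^\tau\le\exp\Big(\sum_\nu\theta_\nu\Delta_\nu(y)+\lambda\alpha+(1-\lambda)\beta+\epsilon\Big).\tag{12}$$

*Case $u\ge\frac13$.* Every $\theta_\nu$ is at most $\frac23+\delta$. Some set of pieces therefore has $\theta$-mass $a\in[\frac13,\frac23+\delta]$. Indeed, take a piece of mass at least $\frac13$ if there is one. Otherwise add pieces until the mass first reaches $\frac13$.

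With $x,x'$ from (A), this set sends $x$ and its complement sends $x'$. We may take $\Delta_\nu=\log\tilde W_x$ on the set and $\Delta_\nu=\log\tilde W_{x'}$ off it. The sum of (12) over $y$ is then at most $e^{-2\epsilon}$.

*Case $u<\frac13$.* By (10), $\lambda\ge\lambda_u>0$, so the leader is not frozen. Hence all its $f_a$ are at most $\delta$, and (11) gives $\sigma\ge\sigma_u-\delta$.

Take $P,x$ from (B). All pieces other than the leader send $x$. Lay the leader's cells end to end in $[0,1]$ with lengths $f_a$. Divide $[0,1]$ into intervals with lengths given by $P$, and let each cell send the symbol at its left endpoint. The law $P'$ of this symbol under $f$ satisfies $\|P'-P\|_\infty\le\delta$.

Output $y$ multiplies the leader's norm by exactly $G_\sigma(P',y)$. So we may take $\Delta_*=\log\tilde G_\sigma(P',\cdot)$, and $\Delta_\nu=\log\tilde W_x$ for the other pieces. Since $\lambda\ge\lambda_u$ and $\alpha\le\beta$, property (B) again bounds the sum of (12) over $y$ by $e^{-2\epsilon}$.

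**Step 5: conclusion.** After $n$ steps,
$$\sum_y\Phi^\circ(\ell,\tilde r)^\tau\le e^{-2\epsilon n}\Psi.$$
By (9), $\log\pi_y(\nu)\le\ell_\nu+\epsilon n+\Gamma$.

Also $r'\le\tilde r+\rho_{\max}^2b/\delta$ entrywise. This is immediate on the diagonal and for pieces of different hypotheses. Two pieces of the same hypothesis were separated at the split of a piece with label length $d\le d(\nu,\nu')$. Their entry then equalled the diagonal value in (9), and it has since grown at rate $\beta\ge\alpha$.

Property (P1) now gives
$$\sum_y\Phi^\circ(\log\pi_y,r')^\tau\le C'e^{-\epsilon n}\Psi.$$

It remains to restore the frozen diagonal terms. By (P2),
$$\Phi(\log\pi_y,r')\le2\Phi^\circ(\log\pi_y,r')+\Big(\sum_{\nu\text{ frozen}}\pi_y(\nu)e^{r'_{\nu\nu}}\Big)^{1/\tau}.$$
Raise this to the power $\tau$ and sum over $y$. Pieces with $d_\nu=D$ have $r'_{\nu\nu}\le r_{\omega\omega}-n$, so by (6) they contribute at most a constant times $e^{-n}\Psi$. Idle pieces give the last term of (7). ∎

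## 4. Sufficiency in Theorem 1

**Reduction to tracking.** Let $\xi_0=S_0$ and $\xi_{t+1}=A\xi_t+Z_t$. The difference $S_t-\xi_t$ is a function of past outputs, so the encoder knows $\xi_t$.

Call $\xi$ *trackable* if some encoder and estimates $\hat\xi_t(Y_0^{t-1})$ achieve $\sup_t\mathbb E|\xi_t-\hat\xi_t|^\eta<\infty$. This is equivalent to $\eta$-stabilizability. In one direction, take $\hat\xi_t=\xi_t-S_t$. In the other, take $U_t=K(\hat\xi_t+S_t-\xi_t)$ with $A+BK$ stable. Then
$$S_{t+1}=(A+BK)S_t+BK(\hat\xi_t-\xi_t)+Z_t,$$
which has bounded $\eta$th moment.

**Admissibility.** Choose coordinates in which $A$ is block diagonal, the eigenvalues within each block have equal modulus, and coordinate $i$ corresponds to $h_i$. Use the sup norm.

Put $g_i=h_i+\iota$, with $\iota>0$ so small that the strict hypotheses of the theorem still hold for $g$. Let
$$\beta=\eta g_1,\qquad\mathcal K=\big\{(\eta\max_ip_i,\ \eta\langle p,g\rangle):p\text{ a probability vector}\big\}.$$
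With $s=1/\max_ip_i$, we have $s\langle p,g\rangle\le H(s)+s\iota$. So (1) gives $\alpha<E_0(\rho)$ on $\mathcal K$. Moreover:

- in case (a), $\alpha=\beta<F$;
- in case (b), $\beta<E_0(\eta)\le E_0(2)$;
- in case (c), $\beta<F_0$.

By the corresponding part of Lemma 4, $(\mathcal K,\beta)$ is admissible.

**Parameters.** Take the constants of Proposition 5, with $e^b$ a perfect $k!$-th power. Let $n$ be large enough that the $n$th power of each block has norm at most the corresponding $e^{ng_i}$. One more lower bound on $n$ appears below.

Put $T=(bD+ng_1)^2$ and $\varphi(s)=T\log\sum_ie^{s_i/T}$ for $s\in\mathbb R^k$. Then $\varphi(s)\ge\max_is_i$, and $\nabla\varphi(s)$ is a probability vector. Hoeffding's lemma gives
$$\varphi(s+v)\le\varphi(s)+\langle\nabla\varphi(s),v\rangle+1\qquad\text{for }|v|\le bD+ng_1.\tag{13}$$

Define the *level* of a vector $z$ as the least integer $j\ge0$ with $|z|\le Le^j/2$. By Markov's inequality, we can choose $L$ so that $\xi_0$ and every $\xi_{t+n}-A^n\xi_t$ have level $j$ with probability at most $e^{-qj}$.

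**Boxes.** At each time $t\in\{0,n,2n,\dots\}$ and for each output history, we maintain a configuration whose hypotheses are determined by $\xi_0,\dots,\xi_t$. Each $\omega$ has a box $Q_\omega$ that contains $\xi_t$ on $\omega$. Its side lengths $e^{s_{\omega,i}}$ are at least $L$, and are equal within each block. The kernel is
$$r_{\omega\omega'}=\eta\max\big\{\varphi(s_\omega),\ \varphi(s_{\omega'}),\ \log\operatorname{diam}(Q_\omega\cup Q_{\omega'})\big\}.$$
In particular, $r_{\omega\omega}=\eta\varphi(s_\omega)$.

Let $\mathcal V_t$ be the sum of the potentials over all histories. Let $\hat\xi_t$ be the centre of the box of a most probable hypothesis. By (6),
$$\mathbb E|\xi_t-\hat\xi_t|^\eta\le\delta^{-\tau}\mathcal V_t.$$
At intermediate times use $\hat\xi_{t+i}=A^i\hat\xi_t$. It therefore suffices to bound $\mathcal V_t$.

Initially the hypotheses are the levels $j$ of $\xi_0$, with centred cubes of side $Le^j$. Since $q>3\eta$, we have $\mathcal V_0<\infty$.

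**One period.** Give $\omega$ the pair in $\mathcal K$ defined by $p=\nabla\varphi(s_\omega)$. To define its digits, choose a block with the largest side. Repeatedly divide that block's cube into $e^b$ congruent subcubes, and record which one contains $\xi_t$.

Declare $\omega$ idle if its largest side is less than $Le^{bD}$. Thus no side is ever cut below $L$.

Let $s^{(d)}$ be the vector of log-sides after $d\le D$ digits. In a block of dimension $k'$, each digit lowers $k'$ coordinates by $b/k'$, and each of them has $p_i=\max p$. So (13) gives
$$\eta\varphi(s^{(d)}+ng)\le r_{\omega\omega}+n\alpha_\omega-\rho_\omega bd+\eta.\tag{14}$$

Run the encoder of Proposition 5. The label of a piece $\nu$ specifies a sub-box, with centre $c_\nu$ and log-sides $s_\nu$.

Split $\nu$ according to the level $j$ of $\xi_{t+n}-A^n\xi_t$. Give $(\nu,j)$ the box with centre $A^nc_\nu$ and sides $2e^{j+ng_i+s_{\nu,i}}$. This box contains $\xi_{t+n}$.

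We claim that the new kernel entry of $(\nu,j)$ and $(\nu',j')$ is at most
$$r'_{\nu\nu'}+\eta(3+j+j').\tag{15}$$
Inequality (14) bounds the two values of $\varphi$ and the side lengths. It remains to note that
$$|A^n(c_\nu-c_{\nu'})|\le e^{1+r'_{\nu\nu'}/\eta}.$$
For pieces of different hypotheses, this follows from $\|A^n\|\le e^{ng_1}$. For pieces of the same hypothesis, both centres lie in one sub-box of depth $d(\nu,\nu')$, and (14) applies. This proves (15).

The new noise is independent of $\xi_0,\dots,\xi_t$ and of all outputs so far. Hence $(\nu,j)$ has mass at most $e^{-qj}\pi_y(\nu)$. By (P1) and (15), the new value of $\Phi$ is at most
$$\Phi(\log\pi_y,r')\cdot\delta^{-1}\sum_{j,j'\ge0}e^{(3\eta-(q/3-\eta)(j+j'))/\tau}.$$
The last factor is finite and independent of $n$, $T$ and $L$.

Finally, idle hypotheses have uniformly bounded $r_{\omega\omega}$, and their total mass over all histories is at most one. So (7) yields
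$$\mathcal V_{t+n}\le C_1e^{-\epsilon n}\mathcal V_t+C_2(n),$$
where $C_1$ is independent of $n$. Choose $n$ with $C_1e^{-\epsilon n}\le\frac12$. Then $\sup_t\mathcal V_t<\infty$. ∎

## 5. Necessity in Theorem 1

We first extend Berlekamp's three-message bound to BMS channels.

**Lemma 6.** On a BMS channel with $F<\infty$, the three error probabilities of any $t$-step feedback code with three messages sum to at least $e^{-tF-O(\sqrt t)}$. The implied constant depends only on the channel.

*Proof.* Let $V_z=e^FW_z^{2/3}W_{1-z}^{1/3}$. Define a law $Q$ on output strings by drawing output $i$ from $V_{z_i}$, with $z_i$ chosen from the past as follows.

Charge a message one unit whenever its symbol differs from $z_i$. Let $z_i$ be the majority symbol until some message has been charged $\lceil t/3\rceil$ units. Then drop that message, and from then on let $z_i$ be the symbol of the more heavily charged survivor. At most one unit is charged per step. So, on every string, two surviving messages finish with at most $\lceil t/3\rceil$ units each.

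Under $Q$, the variables $\Lambda_i=\log(W_{z_i}/W_{1-z_i})(Y_i)$ are bounded. By symmetry, they have a constant conditional mean $\bar\Lambda\ge0$. If message $m$ sends symbols $x_{m,i}$ and has output law $P_m$, then
$$\log\frac Q{P_m}=tF+\sum_i\Big(\mathbf 1\{x_{m,i}\ne z_i\}-\frac13\Big)\Lambda_i.$$
Replacing $\Lambda_i$ by $\bar\Lambda$ changes the sum by a martingale with bounded increments.

Hence, with $Q$-probability at least $\frac12$, two messages satisfy $P_m\ge Qe^{-tF-O(\sqrt t)}$. The decoder is wrong for at least one of them. ∎

Now suppose $\xi$ is trackable. Let $\mu$ be uniform on a bounded set of positive volume on which the density of $S_0$ is bounded below. Condition on the disturbances, and on any randomness in the strategy. It suffices to bound from below, uniformly over encoders and functions $g$, the quantity
$$\mathcal M_t=\sum_y\int P(y|x)\,\big(1+|A^tx-g(y)|\big)^\eta\,d\mu(x).$$
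Here $P(y|x)$ is the law of the first $t$ outputs when $S_0=x$.

Let $\varsigma_i$ be the singular values of $A^t$, replaced by $1$ when smaller than $1$. Weyl's inequality gives $\varsigma_1\cdots\varsigma_j\ge e^{tH(j)}$. So, for every vector $g$, every $r\ge1$ and every $s\in[1,k]$,
$$\mu(|A^tx-g|\le r)\le C\prod_i\min(1,r/\varsigma_i)\le Cr^se^{-tH(s)}.\tag{16}$$

Fix $0<\rho<\eta/s$. Summing (16) over dyadic shells gives
$$\int(1+|A^tx-g|)^{-\eta/\rho}d\mu\le C'e^{-tH(s)}.$$
By Hölder's inequality,
$$\sum_y\Big(\int P(y|x)^{1/(1+\rho)}d\mu\Big)^{1+\rho}\le C''e^{-t\rho H(s)}\mathcal M_t.$$

The left side is at least $e^{-tE_0(\rho)}$. Indeed, appending an output $y'$ multiplies a summand by $G_\rho(P,y')$, for an input law $P$ that depends only on the history. Trackability therefore forces $\rho H(s)\le E_0(\rho)$. Let $\rho\uparrow\eta/s$.

For the second condition, assume $h_1>0$ and $F<\infty$. Apply (16) with $s=1$. For a small $c>0$ and large $t$, three independent samples from $\mu$ have images under $A^t$ that are pairwise more than $ce^{th_1}$ apart, with probability at least $\frac12$.

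Regard these samples as three messages, and decode to the image nearest $g(y)$. Lemma 6 gives
$$\mathcal M_t\ge e^{t(\eta h_1-F)-O(\sqrt t)}.$$
Hence $\eta h_1\le F$. ∎

## 6. Proofs of Theorems 2 and 3

### Theorem 2

*Achievability.* We use the Cantor embedding of [3]. Let $\alpha<F$ for a BMS channel, or $\alpha<F_0$ for a general DMC. Let $0<R<\alpha/E_0^{-1}(\alpha)$.

Choose $\eta>E_0^{-1}(\alpha)$ with $R'=\alpha/\eta>R$. Put $a=e^{R'}$ and $c=2^{R'/R}>2$. For the message bits $m_i$, define
$$\xi_t=a^t\sum_{t_i\le t}m_ic^{-i}.$$
Since $a^{-t_i}\le c^{-i}\le a^{1-t_i}$, this is a scalar process with gain $a$ and bounded independent disturbances. Theorem 1 makes it trackable in $\eta$th moment, because $\eta\log a=\alpha<E_0(\eta)$.

Two bit strings that first differ at $i$ give values at least $\frac{c-2}{c-1}a^{t-t_i}$ apart. Decode to the value nearest $\hat\xi_t$. Markov's inequality bounds the error probability at delay $d$ by $Ka^{-\eta d}=Ke^{-\alpha d}$.

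*Converse.* Take a code of rate $R>0$ and reliability $\alpha$, and send the binary digits of a uniform $x\in[0,1]$. The resulting estimates satisfy
$$\mathbb P\big(e^{Rt}|x-\hat x_t|>2e^{Rd}\big)\le Ke^{-\alpha d}.$$
So $\xi_t=e^{Rt}x$ is trackable for every $\eta<\alpha/R$.

Apply Theorem 1 and let $\eta\uparrow\alpha/R$. This gives $\alpha\le E_0(\alpha/R)$, and for BMS channels also $\alpha\le F$. ∎

### Theorem 3

Let $M=\lceil e^{nR}\rceil$ be the number of messages.

*Achievability.* Fix $\rho>0$ and $0<\alpha<\min\{E_0(\rho),F\}$. Apply Theorem 1(a), with $\eta=\rho$, to $\xi_t=e^{t\alpha/\rho}x$, where $x$ is uniform on $[0,1]$. It gives $\mathbb E|x-\hat x_n|^\rho\le Ce^{-\alpha n}$.

For some shift $v\in[0,1)$, the same bound holds on average over the $M$ points $(i+v)/M$, $0\le i<M$. Use these points as the messages, and decode to the nearest one. The error probability is at most $C(2M)^\rho e^{-\alpha n}$.

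*Converse.* This is the straight-line argument of [9, 10]. If $F=\infty$ there is nothing to prove. Otherwise, let $\rho>0$ attain the supremum in the theorem, and put $I=E_0'(\rho)$. Then either $E_0(\rho)<F$ and $I=R$, or $E_0(\rho)=F$ and $I\ge R$.

Consider the usual tilted channel
$$V_x(y)\propto W_x(y)^{1/(1+\rho)}G_\rho(y)^{\rho/(1+\rho)}.$$
It is symmetric. Differentiating $E_0$ shows that its mutual information under uniform input is $I$, and that its divergence from $W$ is $J=E_0(\rho)-\rho I$. Let $H_V$ be the entropy of $V_0$, and put $Q=(V_0+V_1)/2$.

Fix $0<\theta<R/I$, and generate the first $m=\lfloor\theta n\rfloor$ outputs from $V$. By symmetry, each of $\log V_X(Y)$, $\log W_X(Y)$ and $\log Q(Y)$ forms an i.i.d. sequence, whatever the encoder.

The law of large numbers then gives at least $Me^{mH_V-o(n)}$ pairs (message, output string) such that:

- each pair has likelihood at least $e^{-m(H_V+J)-o(n)}$ under $W$;
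- together the pairs involve at most $e^{m(H_V+I)+o(n)}$ strings.

Since $\theta I<R$, all but a vanishing fraction of these pairs can be grouped into disjoint triples that share an output string. Apply Lemma 6 to the remaining $n-m$ steps of each triple. The average error probability is at least
$$e^{-mJ-(n-m)F-o(n)}.$$

The exponent is therefore at most $\theta J+(1-\theta)F$. As $\theta\uparrow R/I$, this tends in both cases to $\min\{E_0(\rho),F\}-\rho R$. ∎
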